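\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\m}{\mathfrak m_N}
\renewcommand{\b}{\mathbf}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

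\title{Edge Universality for Arbitrary Deformations of Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest eigenvalues of $H+A$, where $H$ is an $N\times N$ Wigner matrix and $A$ is any deterministic self-adjoint matrix. To the $j$-th eigenvalue we attach an explicit fluctuation scale $\sigma_j\in[N^{-2/3},N^{-1/2}]$. For identically distributed entries with a finite fourth moment, we prove that this eigenvalue is asymptotically distributed as in the Gaussian case whenever $\sigma_j=o(N^{-1/2})$. Both conditions are optimal. For deformations of finite rank we obtain universality across the whole BBP transition, under the tail condition of Lee and Yin. We also determine all limit laws of the largest eigenvalue in the universal regime.

The proof rests on an isotropic law for deformed Gaussian matrices whose constants depend neither on $N$ nor on $A$.
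\end{abstract}

\section{Introduction}

The spectrum of a Wigner matrix $H$ fills the interval $[-2,2]$, and its largest eigenvalue has Tracy--Widom fluctuations of order $N^{-2/3}$. A deformation $A$ of finite rank leaves the eigenvalue density unchanged, but each eigenvalue $d>1$ of $A$ produces an outlier of $H+A$ near $d+d^{-1}$. The outlier leaves the bulk in the window $d-1=O(N^{-1/3})$. This is the BBP transition, found for sample covariance matrices by Baik, Ben Arous, and P\'ech\'e \cite{BBP}. The laws inside the window were computed for GUE by P\'ech\'e \cite{Pe}, and for the other Gaussian ensembles by Bloemendal and Vir\'ag \cite{BV1,BV2}.

Knowles and Yin \cite{KY1} treated general Wigner matrices with subexponential entries. They allowed any $A$ of fixed rank and bounded norm whose eigenvalues satisfy $||d_i|-1|\ge(\log N)^{C\log\log N}N^{-1/3}$. Using their isotropic semicircle law (extended in \cite{BEKYY}), they located the extremal eigenvalues, showed that the non-outliers are universal, and found the law of each well-separated outlier. Overlapping outliers were added in \cite{KY2}. Outliers close to the bulk turn out to be universal, while those at a distance of order one are not \cite{CDF,PRS}.

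Inside the window, universality was proved by the moment method for symmetrically distributed entries. F\'eral and P\'ech\'e \cite{FP} did so for one particular deformation of rank one, and Liu and Zou \cite{LZ} for general deformations of fixed rank. For $A$ of large rank, edge universality is known when the deterministic density has a regular square-root edge \cite{LS,KY3,AEKS}, an assumption that rules out critical spikes. For $A=0$, Lee and Yin \cite{LY} showed that the Tracy--Widom law holds if and only if the normalized entries satisfy $\P(|x|>s)=o(s^{-4})$.

Here we work under the following assumptions.
\begin{itemize}
\item[(A1)] The rank, the eigenvalues, and the eigenvectors of $A$ are arbitrary.
\item[(A2)] The entries of $H$ satisfy the tail condition of \cite{LY}. They need not be symmetric or identically distributed.
\end{itemize}
When the fourth moments are bounded, our results read as follows.
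\begin{itemize}
\item[(R1)] The $j$-th eigenvalue of $H+A$ lies within $O(\sigma_j)$ of a point $E_j$, where $E_j$ and $\sigma_j$ are explicit (Theorem \ref{thm:loc}).
\item[(R2)] Its law is universal exactly when $\sigma_j=o(N^{-1/2})$ (Theorems \ref{thm:main} and \ref{thm:sharp}).
\item[(R3)] In this regime the limit laws of the largest eigenvalue are indexed by the sequences $\gamma_1\ge\gamma_2\ge\dots\ge0$ with $\sum_i\gamma_i^3\le1$ (Theorem \ref{thm:limit}).
\end{itemize}
For the BBP transition itself, (A2) suffices (Corollary \ref{cor:BBP}).

\subsection{Outline and main ideas}

Section \ref{sec:results} contains the statements. The only small parameter available is $\sqrt N\sigma_j$, and it may tend to zero arbitrarily slowly. We therefore cannot afford factors of $\log N$, and we use none of the existing local laws.

Section \ref{sec:gauss} treats Gaussian matrices by the method of characteristics, as in \cite{HL,SW,AH}. The usual logarithmic loss is removed by following $\tr|G|^3$ along the flow, where $G$ is the resolvent.

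Section \ref{sec:univ} passes to Wigner matrices in two steps, following the familiar scheme of Gaussian-divisible ensembles \cite{Jo}, moment matching \cite{TV}, and Green function comparison \cite{EYY}.
\begin{enumerate}
\item[(i)] If half of the variance is Gaussian, we regard the other half as part of the deformation. The third moments are then controlled by the invariance of the Gaussian half under reflections in the eigenvectors of this new deformation.
\item[(ii)] We remove the Gaussian half using the interpolation of \cite{KY3}. The a priori bounds are built into the observable, and only a one-sided inequality is proved. This lets us ignore whatever a large entry does to the resolvent.
\end{enumerate}

In Section \ref{sec:limit} we find the limit laws by a Lindeberg argument applied to the eigenvalues of $A$. Section \ref{sec:sharp} deals with the scale $N^{-1/2}$ and with the optimality of the hypotheses.

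\section{Results}\label{sec:results}

\subsection{The setup}

Let $H=N^{-1/2}(x_{ab})$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). The entries $x_{ab}$, $a\le b$, are independent and centred, and their laws may depend on $a,b,N$. For $a\ne b$ we require $\E|x_{ab}|^2=1$, and also $\E x_{ab}^2=0$ if $\beta=2$. We assume that
\begin{equation}\label{tail}
s^4\,\P(|x_{ab}|>s)+s^2\,\P(|x_{aa}|>s)\le\vartheta(s)\qquad(a\ne b,\ s\ge1)
\end{equation}
for a fixed function $\vartheta$ that decreases to zero. Set
\[
\m:=1+\max_{a\ne b}\E|x_{ab}|^4\b1(|x_{ab}|\le\sqrt N)+\max_a\E x_{aa}^2\b1(|x_{aa}|\le\sqrt N).
\]
By \eqref{tail}, $\m=O(\log N)$. We call $H$ \emph{i.i.d.} if the off-diagonal entries share one law, the diagonal entries share one law of finite variance, and neither law depends on $N$. In that case $\E|x_{12}|^4<\infty$ implies \eqref{tail} and $\m=O(1)$. We write $H^G$ for the GOE/GUE matrix, for which $\E x_{aa}^2=2/\beta$.

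Let $A\equiv A_N$ be deterministic and in the symmetry class of $H$. Eigenvalues are listed in decreasing order, $\lambda_1\ge\lambda_2\ge\cdots$, and $d_i:=\lambda_i(A)$. For fixed $j$ define $\omega_j>d_j$, $E_j$, and $\sigma_j$ by
\begin{equation}\label{def}
\begin{gathered}
\frac1N\sum_i\frac1{(\omega_j-d_i\wedge d_j)^2}=1,\qquad
E_j:=\omega_j+\frac1N\sum_i\frac1{\omega_j-d_i\wedge d_j},\\
\sigma_j:=\frac1N\Bigl(\sum_i\frac1{(\omega_j-d_i\wedge d_j)^3}\Bigr)^{1/3}.
\end{gathered}
\end{equation}
Thus $E_1$ is the right edge of the free convolution of the semicircle law with the spectral measure of $A$. We always have $N^{-2/3}\le\sigma_j\le N^{-1/2}$. The smallest eigenvalues are covered by changing the signs of $H$ and $A$.

\subsection{Locations and universality}

\begin{theorem}[Locations]\label{thm:loc}
Fix $j$.
\begin{enumerate}
\item[(i)] For all $N\ge j$, all $A$, and all intervals $I\subset[E_j-K\sigma_j,E_j+K\sigma_j]$,
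\[
\E|\lambda_j(H^G+A)-E_j|\le C_j\sigma_j,\qquad
\P\bigl(\lambda_j(H^G+A)\in I\bigr)\le C_{j,K}|I|/\sigma_j .
\]
\item[(ii)] If $\m=O(1)$ then $(\lambda_j(H+A)-E_j)/\sigma_j$ is tight for every sequence $A$.
\end{enumerate}
\end{theorem}

For a fixed finite set $J$ of indices, define the Kolmogorov distance
\[
\Delta_J:=\sup_{s\in\R^J}\Bigl|\P\bigl(\lambda_j(H+A)\le s_j,\ j\in J\bigr)-\P\bigl(\lambda_j(H^G+A)\le s_j,\ j\in J\bigr)\Bigr| .
\]
The following is our main result.

\begin{theorem}[Universality]\label{thm:main}
If $\m^2\sqrt N\sigma_j\to0$ for all $j\in J$, then $\Delta_J\to0$. In particular, if $\m=O(1)$, it suffices that $\sigma_j=o(N^{-1/2})$ for all $j\in J$.
\end{theorem}

\begin{remark}
By Theorem \ref{thm:loc}(i) and Gaussian concentration, $\sigma_j=o(N^{-1/2})$ holds if and only if $\operatorname{Var}\lambda_j(H^G+A)=o(N^{-1})$. In the language of \cite{Ch}, every superconcentrated extremal eigenvalue is universal.
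\end{remark}

We recall Theorem 1.2 of \cite{BV2}. Suppose that $A$ has fixed rank $k$ and that its nonzero eigenvalues $\theta_i$ satisfy $N^{1/3}(1-\theta_i)\to w_i\in(-\infty,\infty]$. Then
\begin{equation}\label{BV}
\bigl(N^{2/3}(\lambda_j(H^G+A)-2)\bigr)_{j\in J}\Longrightarrow(\Lambda_j^w)_{j\in J},
\end{equation}
where the $-\Lambda^w_j$ are the eigenvalues of a stochastic Airy operator with boundary parameters $w$. For $k=0$, $\Lambda_1^w$ has the Tracy--Widom-$\beta$ law.

\begin{corollary}[The BBP transition]\label{cor:BBP}
Let $k\equiv k_N$ be the rank of $A$. Then $\Delta_J\to0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\m=O(1)$, $k=o(N)$, and $d_j\le1+o(1)$ for $j\in J$.
\item[(ii)] For some $c>0$, $k\le N^{1-c}$ and $d_j\le1+N^{-c}$ for $j\in J$.
\end{enumerate}
In particular, \eqref{BV} holds with $H^G$ replaced by any $H$ satisfying \eqref{tail}.
\end{corollary}

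\begin{remark}
The closest earlier result in the critical window is that of Liu and Zou \cite{LZ}. It allows variance profiles, which we do not, but it requires fixed rank and symmetric entries with moment bounds of sub-Gaussian type. For i.i.d.\ matrices satisfying \eqref{tail}, Kwak \cite{Kw} proved that the tridiagonalization of $H$ from one deterministic vector converges to the stochastic Airy operator. This is closely related to the rank-one case of Corollary \ref{cor:BBP}. Rigidity for Gaussian matrices with a general deformation was studied in \cite{AgH}.
\end{remark}

\begin{theorem}[Optimality]\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item[(i)] Let $A=\diag(d_1,\dots,d_N)$ and suppose that $\sqrt N\sigma_j\not\to0$. Then there is a Wigner matrix with subexponential entries and the variances of $H^G$ such that $\Delta_{\{j\}}\not\to0$.
\item[(ii)] Let $H$ be i.i.d.\ with $\E|x_{12}|^4=\infty$; here \eqref{tail} is not assumed. Then there is a sequence $A$ of rank at most one such that $\sqrt N\sigma_1\to0$ and $\Delta_{\{1\}}\not\to0$.
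\end{enumerate}
\end{theorem}

\begin{remark}
When $\sigma_j\asymp N^{-1/2}$ we prove tightness but do not identify the law. For fixed rank and subexponential entries it is given in \cite{KY1,KY2}. We also do not extend the high-probability sticking bounds of \cite{KY1}.
\end{remark}

\subsection{Distribution of the largest eigenvalue}

Define $\gamma_i^{(N)}:=(N\sigma_1(\omega_1-d_i))^{-1}$. These numbers decrease in $i$, and their cubes sum to one. Every sequence $A$ therefore has a subsequence along which they all converge.

\begin{theorem}[Limit laws]\label{thm:limit}
Suppose that $\m^2\sqrt N\sigma_1\to0$ and that $\gamma_i^{(N)}\to\gamma_i$ for each $i$. Then $(\lambda_1(H+A)-E_1)/\sigma_1$ converges weakly to a law $F_{\beta,\gamma}$ that depends only on $\beta$ and $\gamma$.

If $\gamma$ has finitely many nonzero terms and $g:=(1-\sum_i\gamma_i^3)^{1/3}>0$, then $F_{\beta,\gamma}$ is the law of
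\begin{equation}\label{law}
g\Lambda_1^w-\frac{S^2}{4g^3}-\sum_i\gamma_i,\qquad S:=\sum_i\gamma_i^2,\qquad w_i:=\frac g{\gamma_i}-\frac S{2g^2}\quad(\gamma_i>0).
\end{equation}
In general, $F_{\beta,\gamma}$ is the limit as $r\to\infty$ of the laws \eqref{law} formed from $\gamma_1,\dots,\gamma_r$ and $g:=(1+r^{-1}-\sum_{i\le r}\gamma_i^3)^{1/3}$.
\end{theorem}

\begin{remark}
From \eqref{def} we get $N\sigma_1^2\le\gamma_1^{(N)}$. Hence, if $\m=O(1)$, the Tracy--Widom law holds under the single condition
\[
(\omega_1-d_1)^{-3}=o\Bigl(\sum_i(\omega_1-d_i)^{-3}\Bigr).
\]
This condition of Lyapunov type takes the place of the regularity assumptions of \cite{LS,KY3,AEKS,LaY}. For $\beta=2$, deformations of the Airy kernel with finitely or infinitely many parameters appear in \cite{BP,Di}.
\end{remark}

\section{The Gaussian case: proof of Theorem \ref{thm:loc}(i)}\label{sec:gauss}

\subsection{Preliminaries}

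From now on all matrices are multiplied by $\sqrt N$. We set
\[
X:=\sqrt NH,\qquad W:=\sqrt NH^G,\qquad \e_j:=\sqrt N\sigma_j\in[N^{-1/6},1],
\]
and keep the letters $A,E_j,\omega_j$ for the rescaled quantities. We write $\|\cdot\|_p$ for Schatten norms, $\|\cdot\|_{\ell^p}$ for entrywise norms, and $\|\cdot\|_{L^p}$ for moments. For a matrix $M$ we set $M_{\b u\b v}:=\b u^*M\b v$, $\re M:=(M+M^*)/2$, and $\im M:=(M-M^*)/2\ii$.

Let $G$ be the resolvent of a self-adjoint matrix and let $\im z,\im w>0$. By the spectral theorem, $\|G(z)\b v\|^2=\im G_{\b v\b v}(z)/\im z$ and
\begin{equation}\label{move}
\begin{aligned}
|G_{\b u\b v}(w)-G_{\b u\b v}(z)|&\le\Gamma\bigl(\im G_{\b u\b u}(z)\im G_{\b v\b v}(z)\bigr)^{1/2},\\
|\tr G(w)-\tr G(z)|&\le\Gamma\im\tr G(z),
\end{aligned}
\qquad\Gamma:=\frac{|w-z|}{\im z}\Bigl(1+\frac{|w-z|}{\im w}\Bigr).
\end{equation}

\begin{definition}
A \emph{triple} $(B,\zeta,T)$ consists of a deterministic matrix $B$ in the symmetry class of $W$, a point $\zeta$ with $t:=\im\zeta>0$, and $T\in[1/2,1]$. We associate with it
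\[
R:=(B-\zeta)^{-1},\qquad z:=\zeta-T\tr R,\qquad G(w):=(B+\sqrt TW-w)^{-1}.
\]
We require that $\eta:=\im z=t(1-T\|R\|_2^2)$ be positive, so that $\|R\|_2^2\le2$. For $E\in\R$ and $0<\e\le1$ let $\b S_K:=\{w:|w-E|\le K\e,\ \im w\ge\e/K\}$. The triple is \emph{$K$-regular at $(E,\e)$} if
\[
K^{-1}\le\e t\le K,\qquad\|R\|_3\le K\e,\qquad z\in\b S_K .
\]
\end{definition}

Every $A$ gives rise to regular triples. To see this, take any positive numbers $\mu=(\mu_i)$, and set
\[
p_k:=\sum_i\mu_i^k,\qquad B_\mu:=-\diag(1/\mu_i)-p_1 .
\]
For $B=B_\mu$, $T=1$, and $\zeta=\xi-p_1$ with $\xi:=(1+\ii)t$, we find
\begin{equation}\label{sector}
R_{ii}=\frac{-\mu_i}{1+\xi\mu_i},\qquad z=\xi(1-p_2)+2\ii t^2\sum_i\frac{\mu_i^3}{1+\xi\mu_i}.
\end{equation}
The last term has imaginary part at least $h(t)$ and modulus at most $2h(t)$, where
\[
h(t):=t^2\sum_i\frac{\mu_i^3}{1+t\mu_i}.
\]

Let $A^{(j)}$ be obtained from $A$ by lowering its $j-1$ largest eigenvalues to $\lambda_j(A)$. By interlacing, for every self-adjoint $X$,
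\begin{equation}\label{interlace}
\lambda_j(X+A^{(j)})\le\lambda_j(X+A)\le\lambda_1(X+A^{(j)}).
\end{equation}
Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $(\omega_j-A^{(j)})^{-1}$. Then $A^{(j)}-E_j$ is conjugate to $B_\mu$, and
\begin{equation}\label{mu}
p_2=1,\qquad p_3=\e_j^3,\qquad\e_j^3\le\mu_1\le\e_j .
\end{equation}
For $L\ge1$ and $t=L/\e_j$ we have $L\e_j/2\le h(t)\le L^2\e_j$. Passing from $A^{(j)}$ to $A$ changes $\tr R$ by at most $2j/t$, and $\|R\|_3^3$ by at most $j/t^3$. Hence for $L\ge8j$ both triples $(A^{(j)},\omega_{j,L},1)$ and $(A,\omega_{j,L},1)$, where $\omega_{j,L}:=\omega_j+(1+\ii)L/\e_j$, satisfy
\begin{equation}\label{Areg}
L\e_j/4\le\eta\le|z-E_j|\le3L^2\e_j,\qquad\|R\|_3^3\le2\e_j^3 .
\end{equation}
They are thus $K$-regular at $(E_j,\e_j)$, with $K$ depending only on $L$.

\subsection{The isotropic law}

The main estimate of this section is the following.

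\begin{proposition}\label{prop:iso}
Let $(B,\zeta,T)$ be $K$-regular at $(E,\e)$. Then for $w\in\b S_K$, $p\ge2$, and deterministic $\b u,\b v$,
\[
\|\tr G(w)-\tr R\|_{L^p}\le\frac{C_{K,p}}\e,\qquad
\|(G(w)-R)_{\b u\b v}\|_{L^p}\le\frac{C_{K,p}}\e\|R\b u\|\|R\b v\| .
\]
\end{proposition}

We first prove two lemmas at the point $z$. For a general triple, set
\[
\ell:=t\eta,\qquad n:=t^3\|R\|_3^3,\qquad\rho:=\frac1\ell+\frac n{\ell^2}.
\]

\begin{lemma}\label{lem:flow}
If $\rho\le1$, there is an event $\Omega$ such that for all $p\ge2$
\[
\P(\Omega^c)\le C_p\rho^p,\qquad
\|\b1_\Omega(\tr G(z)-\tr R)\|_{L^p}\le C_p\rho t,\qquad
\E\,\b1_\Omega\,\eta^3\|G(z)\|_3^3\le Cn .
\]
\end{lemma}

\begin{proof}
Let $W_s$ be the matrix Brownian motion with $W_1\overset d=W$. For $0\le s\le T$ define
\begin{gather*}
z_s:=\zeta-s\tr R,\qquad\eta_s:=\im z_s,\qquad G_s:=(B+W_s-z_s)^{-1},\\
D_s:=\tr G_s-\tr R,\qquad Z_s:=\eta_sD_s,\qquad n_s:=\eta_s^3\|G_s\|_3^3 .
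\end{gather*}
We stop all processes when $|Z_s|$ reaches $\ell$, and let $\Omega$ be the event that this does not happen by time $T$. Note that $\ell\ge1$ and
\begin{equation}\label{eta}
\int_0^T\frac{\ell}{\eta_s^2}\,\dd s=T\le1,\qquad
\frac{\dot\eta_s}{\eta_s}=-\|G_s\|_2^2+\frac{\im Z_s}{\eta_s^2}.
\end{equation}
Let $\lambda_i$ be the eigenvalues of $B+W_s$. By It\^o's formula, $\tr\psi(B+W_s)$ has drift
\begin{equation}\label{ito}
\frac12\sum_{i,l}\frac{\psi'(\lambda_i)-\psi'(\lambda_l)}{\lambda_i-\lambda_l}+\Bigl(\frac1\beta-\frac12\Bigr)\sum_i\psi''(\lambda_i),
\end{equation}
and its quadratic variation grows at rate $\frac2\beta\sum_i|\psi'(\lambda_i)|^2$. Divided differences at equal points are read as derivatives.

We begin with $n_s$. Let $\psi(x):=|x-z_s|^{-3}$, $\psi_i:=\psi(\lambda_i)$, and $g_i:=(\lambda_i-z_s)^{-1}$. Then $\psi'(\lambda_i)=-3\psi_i\re g_i$. The motion of $z_s$ adds $3\sum_i\psi_i\re(g_i(D_s-\tr G_s))$ to the drift. Combine the part containing $\tr G_s$ with the double sum in \eqref{ito}. Using $g_l-g_i=(\lambda_i-\lambda_l)g_ig_l$ and symmetrizing, we get
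\[
-\frac32\sum_{i,l}\frac{\psi_i\re g_l-\psi_l\re g_i}{\lambda_i-\lambda_l}
=\frac32\sum_{i,l}\psi_i\psi_l\frac{u(\lambda_i)-u(\lambda_l)}{\lambda_i-\lambda_l},\qquad u(x):=(x-\re z_s)|x-z_s| .
\]
Since $u'(x)\le2|x-z_s|$ and $|x-z_s|$ is convex, the last divided difference is at most $|g_i|^{-1}+|g_l|^{-1}$. The expression is therefore at most $3\|G_s\|_2^2\|G_s\|_3^3$. By \eqref{eta}, this is cancelled by the main term in the derivative of the factor $\eta_s^3$.

For the remaining terms use $|\psi^{(k)}|\le C\psi\eta_s^{-k}$ for $k=1,2$. We find that the drift of $n_s$ is at most $C\ell\eta_s^{-2}n_s$, and its quadratic variation grows at rate at most $C\eta_s^{-2}n_s^2$. Gronwall's inequality and \eqref{eta} give $\E n_s^p\le C_pn^p$.

Next, \eqref{ito} with $\psi(x)=(x-z_s)^{-1}$ yields
\[
\dd Z_s=\Bigl(\tr G_s^2-\|G_s\|_2^2+\frac{\im Z_s}{\eta_s^2}\Bigr)Z_s\,\dd s+\Bigl(\frac2\beta-1\Bigr)\eta_s\tr G_s^3\,\dd s-\eta_s\tr(G_s^2\,\dd W_s).
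\]
The first bracket has real part at most $\ell\eta_s^{-2}$. Both $|\eta_s\tr G_s^3|$ and $\eta_s^2\|G_s\|_4^4$ are at most $n_s\eta_s^{-2}$. By Young's inequality,
\[
\frac{\dd}{\dd s}\E|Z_s|^p\le\frac{C_p\ell}{\eta_s^2}\,\E\bigl[|Z_s|^p+1+(n_s/\ell)^p\bigr].
\]
Since $Z_0=0$, we get $\|Z_T\|_{L^p}\le C_p(1+n/\ell)=C_p\rho\ell$. The lemma follows, using Markov's inequality for the first bound.
\end{proof}

\begin{lemma}\label{lem:block}
Let $B$ be diagonal, let $I$ be a set of at most $k$ indices, and write $M_I$ for the $I\times I$ block of $M$. With probability at least $1-C_{k,p}\rho^p$,
\[
|\tr G(z)-\tr R|\le t,\qquad G(z)_I=R_I+R_I\mathcal FR_I\quad\text{with}\quad\|\mathcal F\|\le t/2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. Let $G'$ be the resolvent at $z$ of the minor with the indices $I$ removed, and let $U$ be the $I^c\times I$ block of $W$. Schur's formula gives
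\[
(G(z)_I)^{-1}=R_I^{-1}+\mathcal E,\qquad\mathcal E:=\sqrt TW_I+T(\tr R-\tr G')+T(\tr G'-U^*G'U).
\]
We have $|\tr G(z)-\tr G'|\le k/\eta\le k\rho t$. By Lemma \ref{lem:flow}, $|\tr G'-\tr R|\le t/8$ outside an event of probability $C\rho^p$. In that case $\|G'\|_2^2\le3t/\eta\le3\rho t^2$. Also $1\le t/\eta\le\rho t^2$. Conditionally on $G'$, the first and third terms of $\mathcal E$ therefore have $L^p$ norm at most $C\rho^{1/2}t$, for every $p$. Hence $\|\mathcal E\|\le t/4$ with the required probability. As $\|R_I\|\le1/t$, we may take $\mathcal F=-\mathcal E(1+R_I\mathcal E)^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:iso}]
We may take $B$ diagonal. For $\Lambda\ge1$ consider the triple with $\zeta':=\re\zeta+\ii\Lambda t$, and mark its quantities with primes. Since $|R'|\le|R|$, we have $\eta'\ge\Lambda\eta$ and $n'\le\Lambda^3n$, so that $\rho'\le C/\Lambda$. Moreover,
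\[
z'-z=(\zeta'-\zeta)\bigl(\eta/t+T\tr((R^*-R')R)\bigr),
\]
which gives $|z'-z|\le\Lambda\eta+2\Lambda^2t^2\|R\|_3^3\le C\Lambda^2\e$. Thus \eqref{move} holds between $z'$ and $w$ with $\Gamma\le C\Lambda^3$.

On the event of Lemma \ref{lem:block} for $\zeta'$ and $I=\{i,l\}$, we have $\im G_{ii}(z')\le2\Lambda t|R_{ii}|^2$ and $\im\tr G(z')\le3\Lambda t$. Using also $|R'-R|\le\Lambda t|R|^2$, we obtain
\[
|(G(w)-R)_{il}|\le C\Lambda^4\e^{-1}|R_{ii}||R_{ll}|,\qquad|\tr G(w)-\tr R|\le C\Lambda^4\e^{-1}
\]
with probability at least $1-C_p\Lambda^{-p}$. Since $\Lambda$ and $p$ are arbitrary, the claim follows for the trace and for basis vectors.

For general $\b u,\b v$, expand in the basis. The diagonal terms are bounded by the Minkowski and Cauchy--Schwarz inequalities. The law of $G(w)-R$ is invariant under conjugation by diagonal sign matrices. By Khintchine's inequality for Rademacher chaos of order two, the off-diagonal terms thus contribute at most
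\[
C_p\Bigl(\sum_{i\ne l}|u_i|^2\,\|G_{il}(w)\|_{L^p}^2\,|v_l|^2\Bigr)^{1/2}\le C\e^{-1}\|R\b u\|\|R\b v\| .\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:loc}(i)}

Write $\e=\e_j$, $E=E_j$, and $\lambda=\lambda_j(W+A)$.

\emph{Lower tail.} Consider the triple $(A^{(j)},\omega_{j,L},1)$, for which $t=L/\e$. By \eqref{Areg}, $\rho\le C/L$. Let $\mathcal V$ be the span of the top $j$ eigenvectors of $A^{(j)}$. On $\mathcal V$ we have $R=-\mu_1/(1+\xi\mu_1)$. By Lemma \ref{lem:block} and $h(t)\le\eta\le2h(t)$, with probability at least $1-C_pL^{-p}$ all unit vectors $\b v\in\mathcal V$ satisfy
\[
\frac{\mu_1^2}{8q(t)}\le\|G(z)\b v\|^2\le\frac{3\mu_1^2}{2q(t)},\qquad q(t):=(1+t\mu_1)^2\frac{h(t)}t .
\]
The ratio $q(t)/t$ is nondecreasing, because $\mu_i\le\mu_1$. Let $z'$ be the point associated with $48L$. Then $\|G(z)\b v\|\ge2\|G(z')\b v\|$ for all $\b v\in\mathcal V$, with probability at least $1-C_pL^{-p}$.

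Some unit vector $\b v\in\mathcal V$ is orthogonal to the top $j-1$ eigenvectors of $W+A^{(j)}$. If $C_1$ is large, then $|x-z'|<2|x-z|$ for all $x<E-C_1L^2\e$. Hence $\lambda_j(W+A^{(j)})<E-C_1L^2\e$ would imply $\|G(z)\b v\|<2\|G(z')\b v\|$. By \eqref{interlace}, we get $\P(\lambda<E-C_1L^2\e)\le C_pL^{-p}$ for $L\ge8j$. Therefore $\E(E-\lambda)_+\le C\e$.

\emph{Upper tail.} We use Gaussian comparison as in \cite{DS}. Let $\b g$ be a standard real or complex Gaussian vector. For unit vectors $\b u,\b v$,
\[
\operatorname{Var}(W_{\b u\b u}-W_{\b v\b v})=\frac4\beta(1-|\b u^*\b v|^2)\le\frac4\beta\|\b u-\b v\|^2=\operatorname{Var}\bigl(2\re\b g^*(\b u-\b v)\bigr).
\]
The Sudakov--Fernique inequality and \eqref{interlace} give
\[
\E\lambda\le\E\max_{\|\b u\|=1}\bigl(A^{(j)}_{\b u\b u}+2\re\b g^*\b u\bigr)\le\omega_j+\E\,\b g^*(\omega_j-A^{(j)})^{-1}\b g=E .
\]
Hence $\E(\lambda-E)_+\le\E(E-\lambda)_+$, and the first claim follows.

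\emph{Density.} Let $\phi(x):=\e^2/((x-E)^2+\e^2)$ and $G:=(W+A-E-\ii\e)^{-1}$. Regard $U:=\phi(W+A)=\e\im G$ as a vector field on the Euclidean space of self-adjoint matrices. Almost surely, the derivative of $\lambda$ along $U$ is $\phi(\lambda)$. Let $\psi(x):=|I\cap(-\infty,x]|$. Gaussian integration by parts and the $L^2$ bound for the Gaussian divergence \cite[Proposition 1.3.1]{Nu} give
\[
\E\,\psi'(\lambda)\phi(\lambda)\le|I|\bigl(\E\|U\|_2^2+\E\|\nabla U\|_{\mathrm{HS}}^2\bigr)^{1/2}.
\]
Here $\|U\|_2^2\le\tr U$ and $\|\nabla U\|_{\mathrm{HS}}\le\e\|G\|_2^2=\e^{-1}\tr U$. By \eqref{Areg} and Proposition \ref{prop:iso}, $\|\tr U\|_{L^2}\le C$. Since $\phi\ge(1+K^2)^{-1}$ on $I$, the second claim follows. \qed

\section{Universality: proof of Theorem \ref{thm:main}}\label{sec:univ}

In this section $\e:=\max_{j\in J}\e_j$, so that $\m\e^{1/2}\to0$. For $a<b$ set $V_x:=x\b e_a\b e_b^*+\bar x\b e_b\b e_a^*$, with $x$ real if $\beta=1$ and complex if $\beta=2$. For $a=b$ set $V_x:=x\b e_a\b e_a^*$, with $x$ real. We write $\nabla_{ab}^k\Phi(Y)$ for the tensor of $k$-th real derivatives of $x\mapsto\Phi(Y+V_x)$ at zero.

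\subsection{Reduction to smooth observables}

Let $f$ be the distribution function with density
\[
f'(y)=\frac1\pi\im\Bigl(\frac2{y-\ii}-\frac1{y-2\ii}\Bigr)=\frac6{\pi(y^2+1)(y^2+4)} .
\]
Fix $K\ge1$ and $\kappa\in(0,1)$, and let $|s_j-E_j|\le K\e_j$. All estimates below are uniform in these $s_j$. For a self-adjoint $Y$ with resolvent $G$, set $G^j:=G(E_j+\ii\e_j)$ and
\begin{gather*}
\cN_j(Y):=\tr f\Bigl(\frac{Y-s_j}{\kappa\e_j}\Bigr),\qquad\cM_j(Y):=\e_j\im\tr G^j,\\
\cQ(Y):=\sum_{j\in J}\Bigl(\e_j^{-4}\sum_{a,b}|G^j_{ab}|^4+\e_j^{-2}\sum_a(\im G^j_{aa})^2+\sum_a|G^j_{aa}|^2+\cM_j(Y)\Bigr).
\end{gather*}
With $w_{j,r}:=s_j+\ii r\kappa\e_j$, the derivatives of $\cN_j$ in a self-adjoint direction $V$ are
\begin{equation}\label{dN}
\partial_V^k\cN_j=\frac{(-1)^{k-1}(k-1)!}\pi\im\tr\bigl[2(G(w_{j,1})V)^k-(G(w_{j,2})V)^k\bigr].
\end{equation}
We shall use that $\tr(PV)^k$ is real when $P$ is self-adjoint.

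Next, we construct a Gaussian-divisible matrix
\[
X^\circ=(X'+W)/\sqrt2
\]
whose off-diagonal entries have the same moments up to order three as those of $X$. Here $X'$ is a Wigner matrix independent of $W$. Its diagonal has the law of that of $W$, and its other entries are uniformly bounded.

By \eqref{tail}, the third moments to be matched are bounded. For $\beta=1$ use a centred variable with values $y$ and $-1/y$; it has variance one and third moment $y-1/y$. For $\beta=2$ use $\frac12\sum_{k=0}^3\mathrm e^{\ii k\pi/4}y_k$, with independent $y_k$ of this type. This suffices because the tensor cubes of four pairwise non-parallel vectors of $\R^2$ span the symmetric $3$-tensors.

Let $F:\R^J\to[0,1]$ be smooth with bounded derivatives, and write $\cN=(\cN_j)_{j\in J}$.

\begin{proposition}\label{prop:div}
The sequence $\cQ(X^\circ+A)$ is tight, and $\E F(\cN(X^\circ+A))-\E F(\cN(W+A))\to0$.
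\end{proposition}

\begin{proposition}\label{prop:three}
The sequence $\cQ(X+A)$ is tight, and $\E F(\cN(X+A))-\E F(\cN(X^\circ+A))\to0$.
\end{proposition}

We first deduce the theorem and its corollary from these two statements.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $F(y)=\prod_jF_j(y_j)$, where $F_j=1$ on $(-\infty,j-2/3]$ and $F_j=0$ on $[j-1/3,\infty)$. Fix $h>0$. Since $|f(y)-\b1(y>0)|\le C|y|^{-3}$, the eigenvalues at distance at least $h\e_j$ from $s_j$ are counted by $\cN_j$ with total error at most $C_{K,h}\kappa^3\cM_j$. If this is at most $1/3$ for all $j$, then
\begin{equation}\label{sandwich}
\b1(\lambda_j\le s_j-h\e_j,\ j\in J)\le F(\cN)\le\b1(\lambda_j\le s_j+h\e_j,\ j\in J).
\end{equation}
The variables $\cM_j$ do not depend on $\kappa$. They are tight for $W+A$ and for $X+A$, by Propositions \ref{prop:iso} and \ref{prop:three}.

Apply Propositions \ref{prop:div} and \ref{prop:three} at the points $s_j\pm h\e_j$. Let $N\to\infty$, then $\kappa\to0$, and then $h\to0$, using the density bound of Theorem \ref{thm:loc}(i). We find that the difference of the two distribution functions tends to zero uniformly on $\{|s_j-E_j|\le K\e_j,\ j\in J\}$, for every $K$. Applied to single indices, this shows that $(\lambda_j(X+A)-E_j)/\e_j$ is tight. Letting $K\to\infty$ gives $\Delta_J\to0$.
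\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BBP}]
For large $N$ we have $d_j\ge0$. If $d_j=0$, then \eqref{def} gives $\mu_1\le CN^{-1/2}$. Otherwise it gives $1\ge\mu_1^2+(1-k/N)(d_j+N^{-1/2}/\mu_1)^{-2}$, so that $\mu_1^2\le k/N+2(d_j-1)_++2N^{-1/2}/\mu_1$. In both cases \eqref{mu} yields
\begin{equation}\label{rank}
\e_j^6\le\mu_1^2\le C\bigl(k/N+(d_j-1)_++N^{-1/3}\bigr).
\end{equation}
Now apply Theorem \ref{thm:main}, recalling that $\m=O(\log N)$.
\end{proof}

\subsection{The Gaussian-divisible case: proof of Proposition \ref{prop:div}}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $L\ge8\max J$ define $m_j:=\tr(A-\omega_{j,L})^{-1}$ and $\zeta_j:=\omega_{j,L}-m_j/2$. For a self-adjoint $B$ set $R_j:=(B-\zeta_j)^{-1}$ and
\[
\chi_L(B):=\prod_{j\in J}\chi\Bigl(\frac{|\tr R_j-m_j|^2}{\e_j^2}\Bigr)\chi\Bigl(\frac{\|R_j\|_3^3}{L\e_j^3}\Bigr),\qquad
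\Phi(B):=\chi_L(B)\,\E_WF\bigl(\cN(B+W/\sqrt2)\bigr).
\]
By \eqref{Areg} we have $L/2\le\e_j\im\zeta_j\le L$. On the support of $\chi_L$, the point $\zeta_j-\frac12\tr R_j$ lies within $\e_j$ of $\omega_{j,L}-m_j$. Hence $(B,\zeta_j,1/2)$ is then regular at $(E_j,\e_j)$, with a constant depending only on $L$.

Let $W'$ be an independent copy of $W$. The triple $(A,\omega_{j,L},1/2)$ has endpoint $\zeta_j$, and $\rho\le3\e_j^2/L^2$ for large $N$. Lemma \ref{lem:flow} and Markov's inequality give
\begin{equation}\label{cutoff}
\E\chi_L(A+W'/\sqrt2)\ge1-C_J/L .
\end{equation}
In the rest of this subsection, constants may depend on $L,K,\kappa,F,J$.

\begin{lemma}\label{lem:der}
For every $C_0$ there is a $C$ such that, for all large $N$ and all $B$,
\[
\sum_{a<b}\Bigl(|\nabla_{ab}^3\Phi(B)|+\sup_{|x|\le C_0}|\nabla_{ab}^4\Phi(B+V_x)|\Bigr)\le C\e .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:div}]
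We use the cumulant expansion, as in \cite{KKP}. For a centred random vector $x$ with $|x|\le C_0$, Taylor's formula gives
\[
\E x_ig(x)=\sum_k\E[x_ix_k]\,\E\partial_kg(x)+\frac12\sum_{k,l}\E[x_ix_kx_l]\,\E\partial_k\partial_lg(x)+O\Bigl(\sup_{|y|\le C_0}|\nabla^3g(y)|\Bigr).
\]
Let $B_\theta:=A+(\sqrt\theta X'+\sqrt{1-\theta}W')/\sqrt2$, and differentiate $\E\Phi(B_\theta)$ in $\theta$. Apply the expansion to the off-diagonal entries of $X'$, and Gaussian integration by parts to all other entries. The second derivatives of $\Phi$ cancel. Lemma \ref{lem:der} then gives $|\E\Phi(B_1)-\E\Phi(B_0)|\le C\e$.

The case $F=1$ and \eqref{cutoff} show that $\E\chi_L(B_1)\ge1-C_J/L-o(1)$. The second claim follows by letting $N\to\infty$ and then $L\to\infty$.

For tightness it suffices to bound $\E_W\cQ(B+W/\sqrt2)$ on the support of $\chi_L$. Put $u_a:=\|R_j\b e_a\|$. By Proposition \ref{prop:iso}, $\E_W\cM_j\le C$ and $\|(G^j-R_j)_{ab}\|_{L^4}\le C\e_j^{-1}u_au_b$. Moreover,
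\[
\sum_{a,b}|(R_j)_{ab}|^4\le\sum_au_a^4\le\|R_j\|_4^4\le C\e_j^4,\qquad
\im(R_j)_{aa}\le C\e_j^{-1}u_a^2,\qquad\sum_a|(R_j)_{aa}|^2\le2 .
\]
Together these give $\E_W\cQ\le C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:der}]
Let first $B$ lie in the support of $\chi_L$. Define
\[
\Theta:=\Bigl(\sum_j\e_j^{-1}|R_j|^2\Bigr)^{1/2},\qquad\tau_a:=\|\Theta\b e_a\|,\qquad u_a:=\sum_j\|R_j\b e_a\| .
\]
By regularity and Jensen's inequality,
\begin{equation}\label{tau}
\|u\|_{\ell^2}\le C,\qquad\|\tau\|_{\ell^4}^2\le\|\tau\|_{\ell^3}^2\le\|\Theta\|_3^2\le C\e .
\end{equation}
Call a matrix $P$ \emph{plain} if it is a function of $B$ with $|P|\le C|R_j|$ for some $j$. Call $P=P(W)$ \emph{small} if it has the following two properties.
\begin{itemize}
\item $\|P_{\b u\b v}\|_{L^4}\le C\|\Theta\b u\|\|\Theta\b v\|$ for all deterministic $\b u,\b v$.
\item $P(SWS)=SP(W)S$ whenever $S=1-2\b y\b y^*$ and $\b y$ is a unit eigenvector of $B$, real if $\beta=1$.
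\end{itemize}
Both classes are closed under adjoints.

\emph{Step 1: the form of the derivatives.} Let $|x|=1$, $V=V_x$, and $1\le k\le4$. We claim that $\partial_V^k\Phi(B)$ is a combination, of bounded total weight, of terms
\begin{equation}\label{term}
\E_W\bigl[\Xi\,(P_1)_{c_1d_1}\cdots(P_k)_{c_kd_k}\bigr].
\end{equation}
Here $\Xi$ is a bounded function of the eigenvalues of $B+W/\sqrt2$. Each $P_i$ is plain or small, and at least one is small. Each of $a$ and $b$ occurs $k$ times among the indices. The $P_i$, the factor $\Xi$, and the moduli of the weights do not depend on $a,b,x$.

By the chain rule, it suffices to write the $r$-th derivatives of $\cN_j$, $\e_j^{-1}\tr R_j$, and $\e_j^{-3}\|R_j\|_3^3$ as such combinations of traces $\tr(P_1V\cdots P_rV)$.

For $\cN_j$, split $G(w)=\re R_j+(G(w)-\re R_j)$ in \eqref{dN}. The first summand is plain. The second is small, by Proposition \ref{prop:iso} and $\im R_j\le C\e_j^{-1}|R_j|^2$. The term with only plain factors is real, so it drops out.

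For $\e_j^{-1}\tr R_j$, the factors are $R_j$ and one copy of the small matrix $\e_j^{-1}R_j^2$.

For the last quantity, set $t_y:=((\im\zeta_j)^2+y^2)^{1/2}$ and $R(y):=(B-\re\zeta_j-\ii t_y)^{-1}$. Then
\[
\|R_j\|_3^3=\frac4\pi\int_0^\infty\tr|R(y)|^4\,\dd y,\qquad|R(y)|\le|R_j|,\qquad\|R(y)\|\le t_y^{-1}.
\]
In the $r$-th derivative of the integrand, the $P_i$ are monomials in $R(y),R(y)^*$ whose degrees $k_i\ge1$ sum to $r+4$. We may assume that $k_1\ge2$. Then $\e_j^{-1}t_y^{k_1-2}P_1$ is small, and $t_y^{k_i-1}P_i$ is plain for $i\ge2$. The total weight is at most $C\e_j^{-2}\int_0^\infty t_y^{-3}\,\dd y\le C$. This proves the claim.

\emph{Step 2: fourth derivatives.} Set $v_a^2:=u_a+\tau_a^2/\e$, so that $\sum_av_a^4\le C$. A plain $P$ satisfies $|P_{cd}|\le C\min(u_c,u_d)\le Cv_cv_d$. A small $P$ satisfies $\|P_{cd}\|_{L^4}\le C\e v_cv_d$. Hence $|\nabla_{ab}^4\Phi(B)|\le C\e v_a^4v_b^4$.

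Now let $B$ be arbitrary. Since $\|R_j\|\le C\e$, the resolvent identity shows that, for $|x|\le C_0$, each weight $v_c$ of $B+V_x$ is within a factor $2$ of that of $B$. If no such $B+V_x$ lies in the support of $\chi_L$, the fourth derivatives vanish. Otherwise $\sum_av_a^4\le C$ holds for $B$, and the bound follows.

\emph{Step 3: third derivatives.} These vanish unless $B$ lies in the support. We sum the absolute value of \eqref{term} over $a,b$, using \eqref{tau}.

Suppose that all three entries are off-diagonal. Then we use H\"older's inequality in $\ell^3$. A plain factor contributes at most $\|P\|_2\le C$, and a small factor at most $C\|\tau\|_{\ell^3}^2\le C\e$.

Otherwise the product has the form $P_{aa}P'_{bb}P''_{ab}$, up to complex conjugation and exchange of $a$ and $b$. If $P''$ is plain, we use the Cauchy--Schwarz inequality. The diagonal of a plain factor contributes $C$, and that of a small factor contributes $C\|\tau\|_{\ell^4}^2\le C\e$. If all three factors are small, the sum is at most $C\|\tau\|_{\ell^3}^6\le C\e^3$.

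In the remaining case $P''$ is small and, by symmetry, $P$ is plain. The sum over $a$ is then at most $C\|\b q_b\|$, where $\b q_b:=\E_W[\Xi P'_{bb}P''\b e_b]$. Let $\b y$ and $S$ be as in the definition of small matrices, and put $\b f:=S\b e_b$. The map $W\mapsto SWS$ preserves the law of $W$ and the value of $\Xi$. Hence $\b y^*\b q_b=-\E_W[\Xi P'_{\b f\b f}P''_{\b y\b f}]$, and so
\[
2\,\b y^*\b q_b=\E_W\bigl[\Xi(P'_{bb}-P'_{\b f\b f})P''_{\b yb}\bigr]+\E_W\bigl[\Xi P'_{\b f\b f}\,\b y^*P''(\b e_b-\b f)\bigr].
\]
We have $\|\Theta\b f\|=\tau_b$ and $\|\Theta(\b e_b-\b f)\|=2|y_b|\|\Theta\b y\|$. If $P'$ is plain, then $P'_{\b f\b f}=P'_{bb}$. Therefore
\[
|\b y^*\b q_b|\le C\pi_b|y_b|\|\Theta\b y\|^2,
\]
where $\pi_b:=|P'_{bb}|$ if $P'$ is plain and $\pi_b:=\tau_b^2$ if $P'$ is small. Summing the squares over an eigenbasis of $B$ gives $\|\b q_b\|\le C\pi_b\|\Theta^2\b e_b\|$. Finally, $\sum_b\|\b q_b\|\le C\|\pi\|_{\ell^2}\|\Theta\|_4^2\le C\e$.
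\end{proof}

\subsection{Removing the Gaussian component: proof of Proposition \ref{prop:three}}\label{sec:three}

Fix $L\ge1$. Constants may again depend on $L,K,\kappa,F,J$. For a self-adjoint $Y$, an index $j\in J$, and $G=G^j$, define
\begin{gather*}
r_a:=\|G\b e_a\|_{\ell^4}+\|G^*\b e_a\|_{\ell^4},\qquad
v_a^2:=|G_{aa}|+\e_j^{-3/2}r_a^2+\e_j^{-1/2}\im G_{aa},\\
\alpha^j_{ab}:=v_av_b+|G_{ab}|+|G_{ba}|,\qquad\alpha_{ab}:=\sum_{j\in J}\alpha_{ab}^j .
\end{gather*}
If $\cQ(Y)\le3L$, the definition of $\cQ$ gives
\begin{equation}\label{alpha}
r_a\le C\e_j,\qquad\alpha^j_{ab}\le C\e_j^{1/2},\qquad\sum_{a,b}\alpha_{ab}^4+\sum_a\alpha_{aa}^2\le C .
\end{equation}
The next lemma shows that $\cQ$ controls its own derivatives.

\begin{lemma}\label{lem:self}
Let $\cQ(Y)\le3L$, and let $\varphi$ be $\cQ$ or one of the $\cN_j$. For some $c>0$,
\[
|\nabla_{ab}^k\varphi(Y+V_x)|\le C\e^{1/2}\alpha_{ab}^k\qquad(a\le b,\ 1\le k\le4,\ |x|\le c/\alpha_{ab}).
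\]
\end{lemma}

\begin{proof}
Fix $j$ and write $\alpha=\alpha^j_{ab}$. For $i,l\in\{a,b\}$ we have $|G_{il}|\le\alpha v_iv_l/(v_av_b)$. The resolvent of $Y+V_x$ is $\sum_{k\ge0}(-GV_x)^kG$. Each factor $V_x$ carries one index $a$ and one index $b$. So for $k\ge1$ the $k$-th term is a sum of at most $2^k$ matrices $Z=G\b e_i\b e_l^*G/(v_iv_l)$, with coefficients of modulus at most $(\alpha|x|)^k$. By the definition of $v$,
\[
\|Z\|_{\ell^4}\le\e_j^{3/2},\qquad\|\diag Z\|_{\ell^2}\le\e_j^{3/2},\qquad\e_j|\tr Z|\le\e_j^{1/2}.
\]
Consider $G/\e_j$ in $\ell^4$, $\diag G/\e_j$ in $\ell^2$, and $\e_j\tr G$. For each of them, the term of degree $k\ge1$ in $x$ is bounded by $\e_j^{1/2}(2\alpha|x|)^k$.

The first four derivatives of a homogeneous polynomial of degree $k$ in two real variables are bounded on the unit disc by $C^k$ times its supremum there. Summing the series for $|x|\le c/\alpha$, we get the claimed derivative bounds for these three quantities. The bound for $\cQ$ follows from H\"older's inequality and $\cQ(Y)\le3L$.

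For $\cN_j$, \eqref{move} gives $G_{il}(w_{j,r})=(\re G)_{il}+O(\e_j^{1/2}v_iv_l)$. The term of \eqref{dN} containing only $\re G$ vanishes. So the Taylor term of degree $k$ of the real analytic function $x\mapsto\cN_j(Y+V_x)$ is at most $\e_j^{1/2}(C\alpha|x|)^k$, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Set $\Phi:=F(\cN)\chi(\cQ/L)\ge0$. It suffices to prove, for all $L$ and $F$, that
\begin{equation}\label{onesided}
\E\Phi(X+A)\ge\E\Phi(X^\circ+A)-o(1).
\end{equation}
Indeed, the case $F=1$ transfers the tightness of $\cQ$. Applying \eqref{onesided} to $F$ and to $1-F$, and letting $L\to\infty$, then gives the second claim.

Let each entry of $X^\theta$ independently equal that of $X$ with probability $\theta$, and that of $X^\circ$ otherwise. Put $Y:=X^\theta+A$ and $Y^{ab}:=Y-V_{x^\theta_{ab}}$. Then
\[
\frac{\dd}{\dd\theta}\E\Phi(Y)=\sum_{a\le b}\E\cD_{ab},\qquad
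\cD_{ab}:=\E_{x,x^\circ}\bigl[\Phi(Y^{ab}+V_x)-\Phi(Y^{ab}+V_{x^\circ})\bigr],
\]
where $x,x^\circ$ are fresh copies of $x_{ab},x^\circ_{ab}$. Choose $C_0$ such that $\P(|x_{ab}^\theta|\le C_0)\ge1/2$ for all $a,b,\theta$. Since $\cD_{ab}$ is independent of $x^\theta_{ab}$,
\[
\frac{\dd}{\dd\theta}\E\Phi(Y)\ge-2\,\E\sideset{}{'}\sum(\cD_{ab})_-,
\]
where $\sum'$ runs over the pairs $a\le b$ with $|x^\theta_{ab}|\le C_0$. We bound this sum for every realization of $Y$.

\textbf{Case (i): $\cQ(Y)\le3L$.} Let $\alpha=\alpha_{ab}(Y)$ and $s:=\min\{\sqrt N,c/(2\alpha)\}$. By \eqref{alpha}, $s\ge c\e^{-1/2}$ after decreasing $c$. For $|x|\le s$, Lemma \ref{lem:self} bounds the $k$-th derivatives of $\Phi(Y^{ab}+V_x)$ by $C\e^{1/2}\alpha^k$.

Let $a<b$. For all $x$, the function $\Phi(Y^{ab}+V_x)$ differs from its cubic Taylor polynomial by at most
\[
C\e^{1/2}\alpha^4|x|^4\b1(|x|\le s)+C(|x|/s)^3\b1(|x|>s).
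\]
The polynomial has the same expectation under $x$ and $x^\circ$. After enlarging $\vartheta$, we may assume that $X^\circ$ also satisfies \eqref{tail}. That condition gives $\E|x|^3\b1(|x|>s)\le4\vartheta(s)/s$. Hence
\begin{equation}\label{Dab}
|\cD_{ab}|\le C\bigl(\m\e^{1/2}+\vartheta(c\e^{-1/2})\bigr)(\alpha^4+N^{-2}).
\end{equation}
For $a=b$, the linear Taylor polynomial gives the same bound with last factor $\alpha^2+N^{-1}$. By \eqref{alpha}, the sum is $o(1)$.

\textbf{Case (ii): $\cQ(Y)>3L$.} Put $y:=x^\circ-x^\theta_{ab}$ and $Y':=Y+V_y$. Since $\Phi\ge0$,
\[
(\cD_{ab})_-\le\P_{x^\circ}\bigl(\cQ(Y')\le2L\bigr).
\]
Suppose that $\cQ(Y')\le2L$. Lemma \ref{lem:self}, applied at $Y'$, shows that $|y|\alpha^j_{ab}(Y')\ge c$ for some $j$; otherwise we would have $\cQ(Y)\le2L+o(1)$. By \eqref{alpha}, $|y|^2\e_j\ge c$.

Let $G=G^j(Y)$ and $u_a:=\|G\b e_a\|$, and mark the quantities of $Y'$ with primes. The resolvent identity gives $u_a'\le(1+|y|/\e_j)u_a\le C|y|^3u_a$. Since $r_a'\le\min\{2u_a',C\e_j\}$, we have $(v_a')^2\le C\e_j^{-1/2}u_a'$. Also $|G'_{ab}|+|G'_{ba}|\le2(u_a'u_b')^{1/2}$. Therefore $\alpha^j_{ab}(Y')\le C|y|^4(u_au_b)^{1/2}$. Combining this with the two lower bounds above, we get
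\[
1\le C|y|^{30}\,\e_j^5\,u_a^2u_b^2 .
\]
Moreover, interlacing gives $\cM_j(Y)\le\cM_j(Y')+4$. Thus $\sum_au_a^2\le C\e_j^{-2}$ for every $j$ that occurs in this way. As $\E_{x^\circ}|y|^{30}\le C$, Markov's inequality bounds the sum by $C\sum_j\e_j=o(1)$.

Integrating over $\theta$ proves \eqref{onesided}.
\end{proof}

\section{The limit laws: proof of Theorem \ref{thm:limit}}\label{sec:limit}

By Theorem \ref{thm:main} we may take $X=W$. Write $\e=\e_1$. Then $\lambda_1(W+A)-E_1$ has the law of $\lambda_1(W+B_\mu)$, with $\mu_i=\e\gamma_i^{(N)}$.

\subsection{Replacing the eigenvalues of the deformation}

We now let $\mu$ and its length vary, keeping $\e$ fixed. Define $\cN$ and $F$ as in Section \ref{sec:univ}, with $J=\{1\}$ and with $E_1$ replaced by $0$. Set
\[
\Psi(\mu):=\chi_0\Bigl(\frac{p_2-1}{\e^2},\frac{p_3}{\e^3}\Bigr)\,\E F(\cN(W+B_\mu)),
\]
where $\chi_0$ is smooth, equals $1$ on $\{0\}\times[\frac12,4]$, and has compact support in $(-\frac1{50},\frac1{50})\times(\frac18,8)$. The function $\Psi$ is symmetric in its arguments.

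\begin{lemma}\label{lem:lind}
For any finite families $\mu^0,\mu,\mu'$ of positive numbers,
\[
|\Psi(\mu^0,\mu)-\Psi(\mu^0,\mu')|\le C_{K,\kappa,F}\Bigl(\sum_{k=2}^3\frac{|p_k(\mu)-p_k(\mu')|}{\e^k}+\frac{p_4(\mu)+p_4(\mu')}{\e^4}\Bigr).
\]
\end{lemma}

\begin{proof}
We first establish two properties of $\Psi$.
\begin{itemize}
\item[(a)] Every partial derivative of order $k$ is bounded by $C_k\e^{-k}$.
\item[(b)] Setting $\mu_i=0$ amounts to deleting $\mu_i$, and $\partial_i\Psi=0$ there.
\end{itemize}

Where the cutoff is nonzero we have $\mu_i\le2\e$ and $\e/24\le h(1/\e)\le8\e$. So the triple in \eqref{sector} with $t=1/\e$ is regular at $(0,\e)$, with an absolute constant. The cutoff itself satisfies (a) and (b).

Let $D:=\diag(\mu_i)$, let $G$ be the resolvent of $W+B_\mu$, and define
\[
\cT(w):=D^{-1}G(w)D^{-1}+D^{-1}=\bigl((w+p_1-W)^{-1}+D\bigr)^{-1},\qquad g(w):=\tr G(w)+w+p_1 .
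\]
Note that $D^{-1}RD^{-1}+D^{-1}=\xi(1+\xi D)^{-1}$, that $|R_{ii}|\le\mu_i$, and that $\tr R=\xi-p_1-z$. Proposition \ref{prop:iso} therefore bounds $\cT_{kl}(w)$ and $g(w)$ by $C/\e$ in every $L^p$, on any set $\b S_{K'}$. By Cauchy's formula, each derivative in $w$ costs a further factor $C/\e$. Direct differentiation gives
\begin{gather*}
\partial_i\cT_{kl}=-\cT_{ki}\cT_{il}+\partial_w\cT_{kl},\qquad\partial_ig=\partial_w(g-\cT_{ii}),\\
\partial_i\cN=\frac1\pi\im\bigl[2(\cT_{ii}-g)(w_{1,1})-(\cT_{ii}-g)(w_{1,2})\bigr],
\end{gather*}
where we used \eqref{dN} and $\im(2w_{1,1}-w_{1,2})=0$. Iterating these formulas proves (a). In particular, $\Psi$ extends smoothly to $\mu_i=0$.

As $\mu_i\to0$, one eigenvalue tends to $-\infty$ and the others tend to those of the minor. Let $G'$ be the resolvent of the minor, and let $\b b$ be the $i$-th column of $W$ without its diagonal entry. By Schur's formula,
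\[
\cT_{ii}-g\longrightarrow-W_{ii}+\b b^*G'\b b-\tr G' .
\]
The limit has mean zero given the minor. This proves (b).

For a family $\nu$ let $c_k(\nu):=\frac1{k!}\partial_x^k\Psi(\nu,x)|_{x=0}$. By (a) and (b),
\[
c_2(\nu,y)-c_2(\nu)=O(y^2\e^{-4}),\qquad c_3(\nu,y)-c_3(\nu)=O(y\e^{-4}).
\]
Hence, both for $\tilde\nu=\nu$ and for $\tilde\nu=(\nu,y)$,
\begin{equation}\label{add}
\Psi(\nu,y)-\Psi(\nu)=c_2(\tilde\nu)y^2+c_3(\tilde\nu)y^3+O(y^4\e^{-4}).
\end{equation}
Let $\nu_\theta$ consist of $\mu^0$, of each $\mu_i$ with probability $1-\theta$, and of each $\mu_i'$ with probability $\theta$, all independently. The derivative of $\E\Psi(\nu_\theta)$ in $\theta$ is a signed sum of expected increments \eqref{add}. We take $\tilde\nu=\nu_\theta$ in each of them and get
\[
\frac{\dd}{\dd\theta}\E\Psi(\nu_\theta)=\sum_{k=2}^3\E c_k(\nu_\theta)\bigl(p_k(\mu')-p_k(\mu)\bigr)+O\Bigl(\frac{p_4(\mu)+p_4(\mu')}{\e^4}\Bigr).
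\]
Since $|c_k|\le C\e^{-k}$, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:limit}}

Fix $r$. Let $\mu^0=(\mu_1,\dots,\mu_q)$ consist of the $\mu_i$ with $i\le r$ and $\gamma_i>0$, and let $\mu$ consist of the others. Set $S:=\sum_{i\le q}\gamma_i^2$ and $g^3:=1+r^{-1}-\sum_{i\le q}\gamma_i^3$. Let $\mu'$ consist of $n:=\lceil(g\e)^{-6}\rceil$ copies of $y:=(p_2(\mu)/n)^{1/2}$. Then
\begin{gather*}
p_2(\mu')=p_2(\mu)=1-(S+o(1))\e^2,\qquad p_3(\mu')-p_3(\mu)=(r^{-1}+o(1))\e^3,\\
p_4(\mu)+p_4(\mu')\le(r^{-1/3}+o(1))\e^4 .
\end{gather*}
For the last bound we used $\gamma_{q+1}\le r^{-1/3}$. For large $N$ the cutoff $\chi_0$ equals one at both $(\mu^0,\mu)$ and $(\mu^0,\mu')$.

The matrix $W+B_{(\mu^0,\mu')}$ is a Gaussian matrix of size $n':=n+q$, plus a deformation of rank $q$ with eigenvalues $1/y-1/\mu_i$, minus the constant $1/y+ny+\sum_{i\le q}\mu_i$. We have
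\[
\frac1y+ny=2\sqrt{n'}+\Bigl(\frac{S^2}{4g^3}+o(1)\Bigr)\e,\qquad
(n')^{1/3}\Bigl(1-\frac{1/y-1/\mu_i}{\sqrt{n'}}\Bigr)\longrightarrow\frac g{\gamma_i}-\frac S{2g^2}.
\]
By \eqref{BV}, its largest eigenvalue divided by $\e$ converges weakly to the variable \eqref{law}, which we call $Z_r$.

By Theorem \ref{thm:loc}(i), $(\lambda_1(W+A)-E_1)/\e$ is tight. Let $Z$ be a subsequential limit. Proposition \ref{prop:iso} gives $\E\cM_1\le C$ for both matrices, uniformly in $r$. Combining \eqref{sandwich} with Lemma \ref{lem:lind}, we find for all $s\in\R$ and $h,\delta>0$ that
\[
\P(Z<s-h)\le\P(Z_r\le s+h)+\delta+C_{s,h,\delta}\,r^{-1/3},
\]
and likewise with $Z$ and $Z_r$ exchanged. Hence $Z_r\Rightarrow Z$ as $r\to\infty$. The law of $Z$ thus depends only on $\beta$ and $\gamma$, which proves convergence.

If $\gamma$ has finitely many nonzero terms and $\sum_i\gamma_i^3<1$, take $r$ large and omit $r^{-1}$ from the definition of $g$. The error in Lemma \ref{lem:lind} is then $o(1)$, and we obtain \eqref{law}. \qed

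\section{The scale $N^{-1/2}$: proof of Theorems \ref{thm:loc}(ii) and \ref{thm:sharp}}\label{sec:sharp}

We shall use the following reformulation of \eqref{def}:
\begin{equation}\label{min}
E_j=\min_{\omega>\lambda_j(A)}\bigl(\omega+\tr(\omega-A^{(j)})^{-1}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:loc}(ii)]
By Theorems \ref{thm:loc}(i) and \ref{thm:main}, and by passing to subsequences, we may assume that $\e_j\ge c$. By \eqref{interlace} we may also assume that $A=A^{(j)}$, provided we bound $\lambda_1(X+A)$ from above and $\lambda_j(X+A)$ from below.

\emph{Upper bound.} Let $r\equiv r_N\to\infty$ arbitrarily slowly. Add $r$ Gaussian rows and columns to $X$, and add to $A$ a diagonal block $\lambda_1(A)I_r$. This does not decrease the largest eigenvalue. By \eqref{mu} and \eqref{min}, the enlarged deformation has $\e_1\le r^{-1/6}$ and $E_1\le E_j+2\sqrt r$. Theorems \ref{thm:loc}(i) and \ref{thm:main} give $\P(\lambda_1(X+A)>E_j+3\sqrt r)\to0$, as required.

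\emph{Lower bound.} Take the triple $(A,\omega_{j,L},1)$ with $L$ large, so that $\eta\ge cL$. Here constants do not depend on $L$. Let $\b v_1,\dots,\b v_j$ be the top eigenvectors of $A$. Then $R\b v_i=\varrho\b v_i$, with $c/L\le|\varrho|\le1/t$. For $G=(Y-z)^{-1}$ set
\[
M:=(G_{\b v_i\b v_l}/\varrho)_{i,l\le j},\qquad\Phi(Y):=F(M)\,\chi(\|G\|_2^2/C_1).
\]
The function $F$ is smooth, takes values in $[0,1]$, equals $1$ for $\|M-1\|\le1/2$, and vanishes for $\|M-1\|\ge3/4$. For large $C_1$, Lemma \ref{lem:block} gives $\E\Phi(W+A)\ge1-C/L$.

If $\Phi(Y)>0$, then $|G_{\b v\b v}|\ge c/L$ for every unit vector $\b v$ in the span of the $\b v_i$. Choosing $\b v$ orthogonal to the top $j-1$ eigenvectors of $Y$ gives $\lambda_j(Y)\ge E_j-CL^2$. So it suffices to show that $\E\Phi(X+A)-\E\Phi(W+A)\to0$ as $L\to\infty$, uniformly in large $N$.

We interpolate as in Section \ref{sec:three}, with $W$ in place of $X^\circ$. Changing one entry changes $\|G\|_2^2=\eta^{-1}\im\tr G$ by at most $4\eta^{-2}$. Hence all $\cD_{ab}$ vanish unless $\|G\|_2^2\le3C_1$, which we now assume. Let $P$ be one of the matrices $G^2/\eta$ and $G\b v_l\b v_i^*G/\varrho$. The Taylor terms of $\eta^{-1}\tr G$ and of $M$ have the form $\pm\tr(PV_x(GV_x)^{k-1})$. Set
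\[
v_a^2:=\|G\b e_a\|+L^{1/2}\sum_i\bigl(|G_{a\b v_i}|+|G_{\b v_ia}|\bigr).
\]
Since $\|G\|\le C/L$, we have
\[
\sum_av_a^4\le C,\qquad v_a^2\le CL^{-1/2},\qquad|G_{ab}|\le v_av_b,\qquad|P_{ab}|\le CL^{-1/2}v_av_b,\qquad\|P\|_2\le C/L .
\]
Thus the conclusion of Lemma \ref{lem:self} holds for $\Phi$, with $\alpha_{ab}=v_av_b$ and with $1/L$ in place of $\e$. The third moments no longer match, so \eqref{Dab} acquires the extra term $C|\nabla_{ab}^3\Phi(Y)|$ for $a<b$.

This derivative is a bounded combination of products of three entries of $G$, $P$, and their adjoints. At least one factor is of type $P$, and each of $a,b$ occurs three times. By the Cauchy--Schwarz inequality, the sum of such a product over $a,b$ is at most the product of the three Hilbert--Schmidt norms, which is $O(1/L)$. Altogether, $\sum'|\cD_{ab}|\le C(L^{-1/2}+\vartheta(cL^{1/2}))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
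Pass to a subsequence with $\e_j\ge c$. Obtain $X$ from $W$ by replacing $W_{11},\dots,W_{jj}$ with independent Laplace variables of the same variance. Since $\E\lambda_j(W+A)\le E_j$, Gaussian concentration gives
\begin{equation}\label{gausstail}
\P\bigl(\lambda_j(W+A)\ge E_j+u\bigr)\le\mathrm e^{-u^2/4}\qquad(u\ge0).
\end{equation}
Let $\Pi$ be the projection onto the first $j$ coordinates. Insert $1/x\ge2\mu_i-\mu_i^2x$ into the $i$-th term of \eqref{min}. This gives
\[
E_j(A+u\Pi)\ge E_j(A)+\mu_1^2u\ge E_j(A)+c^6u .
\]
For large $u$, Theorem \ref{thm:loc}(i) shows that with probability at least $1/2$ we have both $\lambda_j(W+A+u\Pi)\ge E_j+c^6u-C$ and $\max_{i\le j}W_{ii}\le u$. Independently, all the Laplace variables exceed $2u$ with probability at least $\mathrm e^{-Cu}$. When both events occur, $X\ge W+u\Pi$. Hence
\[
\P\bigl(\lambda_j(X+A)\ge E_j+c^6u-C\bigr)\ge\tfrac12\mathrm e^{-Cu}.
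\]
For a large fixed $u$, comparison with \eqref{gausstail} shows that $\Delta_{\{j\}}\not\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Suppose first that $s^4\P(|x_{12}|>s)\not\to0$. We argue as in \cite{LY}. Along a subsequence, some off-diagonal entry exceeds $4\sqrt N$ in modulus with probability at least $c$. Since $\max_a|x_{aa}|=o(\sqrt N)$ in probability, $\lambda_1(X)\ge3\sqrt N$ with probability at least $c/2$. So we may take $A=0$.

Now suppose that \eqref{tail} holds. Fix $d>1$ and take $A=\sqrt Nd\,\b e_1\b e_1^*$. By \eqref{min}, $E_1/\sqrt N\to d+1/d>2$. By Theorem \ref{thm:loc}(i), there is a $C_2$ such that $\P(|\lambda_1(W+A)-E_1|\le C_2)\ge1/2$. We claim that
\begin{equation}\label{spread}
\P\bigl(|\lambda_1(X+A)-E_1|\le C_2\bigr)\to0 .
\end{equation}

Let $X_1$ be the minor without the first index, and let $\b b$ be the rest of the first column. By Corollary \ref{cor:BBP}(ii) with $A=0$, $\|X_1\|/\sqrt N\to2$ in probability. We condition on $X_1$, and may assume that $R:=(E_1-X_1)^{-1}$ satisfies $cN^{-1/2}\le R\le CN^{-1/2}$. If $X+A$ has an eigenvalue within $C_2$ of $E_1$, Schur's formula gives
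\[
|\sqrt Nd+x_{11}-E_1+\b b^*R\b b|\le C(1+\|\b b\|^2/N).
\]
The right-hand side and $x_{11}$ are tight. The off-diagonal part of $\b b^*R\b b$ is centred and has variance at most $2\|R\|_2^2\le C$. So it suffices to show that $Z:=\sum_aR_{aa}|b_a|^2$ lies in any given interval of fixed length $L$ with probability $o(1)$.

We use Esseen's concentration inequality \cite[Chapter 2]{Pet}. For a sum of independent variables with symmetrizations $\tilde Z_a$, it bounds this probability by $C(\sum_a\E\min\{\tilde Z_a^2/L^2,1\})^{-1/2}$. In our case the sum is at least
\[
c\,\E\min\bigl\{(|x_{12}|^2-|x_{13}|^2)^2/L^2,\,N\bigr\},
\]
which diverges because $\E|x_{12}|^4=\infty$. This proves \eqref{spread}.

Hence $\liminf\Delta_{\{1\}}\ge1/4$ for every fixed $d>1$. The same then holds for a sequence $d_N$ that decreases to $1$ slowly enough. For this sequence, \eqref{rank} gives $\sqrt N\sigma_1\to0$.
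\end{proof}

\end{document}
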